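\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
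\DeclareMathOperator{\Gr}{Gr}

\title[Birationally rigid Fano varieties]{Birationally rigid Fano varieties with\\ infinite automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $G$-birationally rigid Fano variety with infinite automorphism group is toric or rational homogeneous, with finitely many exceptions in all dimensions taken together. The group $G$ can be finite or infinite. We find exceptions of dimensions $5$, $8$, $14$ and $26$.
\end{abstract}

\maketitle

Unless another field is specified, we work over $\CC$.

\section{Introduction}

Let $X$ be a Fano variety with terminal singularities, and let $G$ be an algebraic subgroup of $\Aut(X)$, possibly a finite one. If $\Cl(X)^G$ has rank $1$, then $X$ is a $G$-Mori fibre space over a point and is called a \emph{$G$-Fano variety}. Such a variety is
\begin{itemize}
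\item \emph{$G$-solid} if every $G$-Mori fibre space $G$-birational to $X$ has a point as its base;
\item \emph{$G$-birationally rigid} if, in addition, all of them are $G$-isomorphic to $X$;
\item \emph{$G$-birationally super-rigid} if, in addition, its $G$-birational self-maps are biregular.
\end{itemize}
These notions are basic tools in the study of conjugacy in Cremona groups \cite{CS16}.

If $\Aut(X)$ is infinite, then $X$ is ruled. Nevertheless, $X$ can be $G$-birationally rigid, even for finite $G$, and many of the best studied rigid varieties are of this kind. For suitable finite groups, this happens for $\PP^3$ \cite{CS19}, for $\PP^4$, $\PP^5$ and $\PP^7$ \cite{CMS}, and for the quintic del Pezzo threefold $V_5$ \cite{CS16}. Cheltsov, Dubouloz and Kishimoto \cite{CDK} treated toric threefolds with large subgroups of the normalizer of the torus. They found that the rigid ones are $\PP^1\times\PP^1\times\PP^1$ and a singular divisor in $(\PP^1)^4$; see also \cite{Stor1}. For connected groups acting on threefolds, see \cite{Umemura,BFT}.

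These results concern a given variety, or varieties of a given type or dimension. They leave open the general question: which Fano varieties with infinite automorphism group are $G$-birationally rigid for some $G$? We show that toric and homogeneous varieties account for all but finitely many of them.

\begin{theorem}
\label{theorem:main}
There is a finite set $\mathcal{E}$ of Fano varieties with the following property. Let $X$ be a Fano variety of any dimension that is $G$-birationally rigid for some algebraic subgroup $G\subseteq\Aut(X)$. If $\Aut(X)$ is infinite, then one of the following holds:
\begin{enumerate}
\item[(i)] $X$ is toric, and $\Aut^0(X)$ is its torus;
\item[(ii)] $X$ is rational homogeneous;
\item[(iii)] $X$ is isomorphic to a member of $\mathcal{E}$.
\end{enumerate}
If $X\in\mathcal{E}$, then $\Aut^0(X)$ has an affine open orbit. It is semisimple with at most $51$ simple factors, each of rank less than $300$.
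\end{theorem}

The set $\mathcal{E}$ depends neither on $G$ nor on the dimension. In particular, above some absolute dimension, a $G$-birationally rigid Fano variety that is neither toric nor homogeneous has a finite automorphism group.

The Galois group can play the role of $G$, so we also obtain a result on birational rigidity in the classical sense.

\begin{theorem}
\label{theorem:fields}
The set $\mathcal{E}$ can be chosen so that the following also holds. Let $\Bbbk$ be any subfield of $\CC$, and let $X_\Bbbk$ be a Fano variety that is $G$-birationally rigid over $\Bbbk$, where $G$ is an algebraic $\Bbbk$-subgroup of its automorphism group, possibly trivial. If $X=X_\Bbbk\times_\Bbbk\CC$ has infinite automorphism group, then $X$ satisfies \textup{(i)}, \textup{(ii)} or \textup{(iii)}.
\end{theorem}

The proof also gives

\begin{corollary}
\label{corollary:main}
Let $X$ be a $G$-birationally rigid Fano variety. Then $\Aut(X)$ is reductive. If $\Aut(X)$ is infinite and $X\notin\mathcal{E}$, then $X$ has a (singular) K\"ahler--Einstein metric.
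\end{corollary}

Case (iii) cannot be omitted, because of $V_5$. We find five further exceptions among the smooth symmetric varieties described by Ruzzi \cite{Ruzzi}. Four of them come from Freudenthal's magic square.

\begin{theorem}
\label{theorem:examples}
Let $X$ be either the Cayley Grassmannian or a general hyperplane section of one of the varieties $\mathrm{LG}(3,6)$, $\Gr(3,6)$, $\mathrm{OG}_+(6,12)$ and $E_7/P_7$. Then $X$ is $\Aut(X)$-birationally super-rigid, and $X\in\mathcal{E}$.
\end{theorem}

We do not determine $\mathcal{E}$, and the numerical bounds in Theorem~\ref{theorem:main} are crude.

\begin{question}
Is $26$ the largest dimension of a variety that must be included in $\mathcal{E}$?
\end{question}

Rigidity need not pass to overgroups \cite{Stor2}, so we cannot assume that $G=\Aut(X)$. Enough of it survives, however, when we enlarge $G$ by the connected group $S=\Aut^0(X)$. This reduces Theorem~\ref{theorem:main} to the case where $S$ is semisimple and has an affine open orbit $S/H$. Then $-K_X\sim_\QQ aE$, where $E$ is the boundary. We bound $a$ from above using the growth of volume on $S/H$, and from below using the fact that pole orders along $E$ are integers. For large $S$, the two bounds force $S/H$ to have a homogeneous compactification, which contradicts rigidity. No classification of maximal subgroups or of finite simple groups is used.

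The paper is organized as follows. Section~\ref{section:preliminaries} collects known results. In Section~\ref{section:orbits}, we reduce to affine open orbits. In Section~\ref{section:inequalities}, we prove the two bounds on $a$. In Section~\ref{section:large}, we exclude large groups $S$, and in Section~\ref{section:bounded}, we show that the remaining groups give finitely many varieties. Theorem~\ref{theorem:examples} is proved in Section~\ref{section:examples}.

\section{Preliminary results}
\label{section:preliminaries}

\subsection{Equivariant models}
\label{subsection:models}
We prove Theorems~\ref{theorem:main} and~\ref{theorem:fields} together; the former is the case $\Bbbk=\CC$. Let $X_\Bbbk$, $X$ and $G$ be as in Theorem~\ref{theorem:fields}. The linear algebraic group $S=\Aut^0(X)$ is non-trivial and is defined over $\Bbbk$.

Let $\GG$ be the group of automorphisms of the scheme $X$ generated by $\Aut(\CC/\Bbbk)$ and the complex points of $G$ and $S$. For $\Bbbk=\CC$, this is just $GS$. The group $\Cl(X)^\GG$ has rank $1$, and $\GG$-invariant subvarieties and spaces of regular functions are defined over $\Bbbk$. The group $\GG$ acts on $S$ by semilinear automorphisms, which respect radicals, normalizers and centralizers. If $S$ is semisimple, then $S$ and its simple modules are defined over $\QQ$. In this case, $\GG$ permutes the isomorphism classes of simple modules through automorphisms of the Dynkin diagram.

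We use equivariant resolution and the equivariant Minimal Model Program with scaling over $\Bbbk$, see \cite{BCHM,Prokhorov}. Being connected, $S$ acts on every step of such a program. By a \emph{model} we mean the complexification of a $GS$-Mori fibre space over $\Bbbk$ that is equivariantly birational to $X_\Bbbk$. Since $S$ acts trivially on class groups, models are also $G$-Mori fibre spaces. Thus rigidity implies the following condition, which is all that we use:
\begin{itemize}
\item[$(\bigstar)$] every model has a point as its base, and is isomorphic to $X$ as a complex variety.
\end{itemize}

\subsection{Affine homogeneous spaces}
\label{subsection:homogeneous}
In this subsection, $S$ is any connected semisimple group, $H$ is a reductive subgroup, and $S$ acts on $O=S/H$ with finite kernel. We denote Lie algebras by the corresponding Gothic letters.

The variety $O$ is affine and has no non-constant units. The Killing form of $\fs$ is non-degenerate on $\fh$, so $H$ acts on $\fs/\fh$ with determinant $\pm1$. Hence $2K_O$ has a nowhere vanishing $S$-invariant section $\Omega$, unique up to a scalar.

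A \emph{boundary divisor} is a prime divisor $F\subset Y\setminus O$ on a normal projective $S$-equivariant compactification $Y$ of $O$. We identify it with its valuation. For a non-zero finite-dimensional submodule $W\subset\CC[O]$, put
$$
a_F=-\tfrac12\,\mathrm{ord}_F(\Omega),\qquad
\delta_F(W)=\max_{0\ne f\in W}\big(-\mathrm{ord}_F(f)\big).
$$
Then $K_Y\sim_\QQ-\sum a_FF$. If $W$ is simple, then all its non-zero elements have the same order along $F$, because the filtration by order consists of submodules.

Fix a maximal torus and a Borel subgroup $T\subset B\subset S$. Let $2\rho$ be the sum of the positive roots, and let $\Lambda^+$ be the set of highest weights occurring in $\CC[O]$. We need the local structure theorem.

\begin{theorem}[\cite{BLV,Knop}, see {\cite[\S4.2]{Timashev}}]
\label{theorem:local}
There exist a parabolic subgroup $P=P_u\rtimes L$ with $B\subseteq P$ and $T\subseteq L$, a quotient torus $T'$ of $L$, a variety $C$, and a $P$-invariant open subset of $O$ isomorphic to $P_u\times T'\times C$. Here $P_u$ acts by translations on the first factor, and $L$ acts by conjugation on $P_u$, by translations on $T'$, and trivially on $C$.
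\end{theorem}

In particular, every weight in $\Lambda^+$ is a character of $T'$, and $[L,L]$ fixes a point of $O$. It follows that $L$ contains no simple factor of $S$. Let
$$
\kappa=\text{the sum of the roots of }P_u.
$$
This weight is dominant and is non-zero on every simple factor. Hence $\langle\kappa,\lambda\rangle>0$ for every dominant cocharacter $\lambda\ne0$ of $T$. The next lemma is a standard computation in Luna--Vust theory \cite{LV,Timashev}.

\begin{lemma}
\label{lemma:central}
For every dominant cocharacter $\lambda\neq0$, there are a boundary divisor $F$ and an integer $c\geqslant1$ such that
$$
c\,a_F=c+\langle\kappa,\lambda\rangle,\qquad c\,\delta_F(W)=\langle\mu,\lambda\rangle
$$
for every simple submodule $W\subset\CC[O]$ of highest weight $\mu$.
\end{lemma}

\begin{proof}
For $f\in\CC(O)$, let $v(f)$ be the order at $t=0$ of $f(g\lambda(t)x)$, where $(g,x)$ is generic in $S\times O$. This is an $S$-invariant valuation. Write $g=bu^-$, where $b\in B$ and $u^-$ lies in the opposite maximal unipotent subgroup. Then
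$$
g\lambda(t)x=b\lambda(t)x(t),\qquad x(t)=\lambda(t)^{-1}u^-\lambda(t)x,
$$
and $x(t)$ tends to a generic point of $O$ as $t\to0$. In the coordinates of Theorem~\ref{theorem:local}, our arc is therefore $(u(t),\bar\lambda(t)z(t),y(t))$, where $\bar\lambda$ is the image of $\lambda$ in $T'$, and $(u(0),z(0),y(0))$ is a generic point.

Since $\Omega$ is $P$-invariant, we have
$$
\Omega=z^{-2\kappa}\,\psi(y)\Big(du\wedge\frac{dz}{z}\wedge dy\Big)^{\otimes2},
$$
where $du$ and $dz/z$ are invariant volume forms on $P_u$ and $T'$, $dy$ is a rational volume form on $C$, and $\psi\in\CC(C)$. In particular, $2\kappa$ is a character of $T'$, so that $\bar\lambda\ne0$.

Write $\bar\lambda$ as $c$ times a primitive cocharacter, and let $\Delta$ be the toric divisor attached to the latter. Then $v=c\cdot\mathrm{ord}_F$ for $F=P_u\times\Delta\times C$. Successive blow-ups of its centres realize $F$ as a boundary divisor. The first formula follows from the expression for $\Omega$. The second holds because a highest weight vector of weight $\mu$ equals $z^{-\mu}$ times a function on $C$.
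\end{proof}

\subsection{Finite groups of matrices}
We call a matrix of finite order \emph{small} if all its eigenvalues have the form $e^{2\pi ix}$ with $|x|<\frac1{13}$. The following fact goes back to Bieberbach and Frobenius.

\begin{lemma}
\label{lemma:Frobenius}
Any two small elements of a finite matrix group commute.
\end{lemma}

\begin{proof}
We may assume that the group is unitary. A small element $g$ satisfies $\|g-1\|<2\sin\frac{\pi}{13}<\frac12$ in the operator norm. Let $g$ and $h_0$ be small, and put $h_{j+1}=gh_jg^{-1}h_j^{-1}$. Then
$$
\|h_{j+1}-1\|\leqslant2\|g-1\|\,\|h_j-1\|,
$$
so $h_j=1$ for large $j$. By descending induction, it suffices to show that if $h_{j+1}$ commutes with $g$, then so does $h_j$.

In this situation, $g$ and $h_jgh_j^{-1}$ commute. If they are different, they have a common eigenvector $h_jw$ with different eigenvalues. Then $w$ and $h_jw$ are eigenvectors of $g$ with different eigenvalues, so they are orthogonal. This contradicts $\|h_j-1\|<\frac12$.
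\end{proof}

\section{Open orbits and their stabilizers}
\label{section:orbits}

We return to the setting of Section~\ref{subsection:models}. The first lemma says that the action is primitive in the sense of Lie. For tori, this is part of the solidity criterion in \cite[\S3]{CDK}. The division into cases that follows it is classical, cf.~\cite{Golubitsky,Umemura}.

\begin{lemma}
\label{lemma:primitive}
The group $S$ has an open orbit $O\subseteq X$. Let $H$ and $\GG_o$ be the stabilizers of a point $o\in O$ in $S$ and in $\GG$. Then no connected closed subgroup $Q$ with $H^0\subsetneq Q\subsetneq S$ is normalized by $\GG_o$.
\end{lemma}

\begin{proof}
If there is no open orbit, consider the family of general $S$-orbits. If $Q$ exists, consider the fibres $gQo$ of the map $S/H\to S/QH$; note that $\GG=S\GG_o$. In both cases, we get a $\GG$-invariant partition of an open subset of $X$ into unirational subvarieties of positive dimension and positive codimension. It defines a $GS$-equivariant rational fibration over $\Bbbk$. Resolving it and running the relative Minimal Model Program, we obtain a model with a positive-dimensional base. This contradicts $(\bigstar)$.
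\end{proof}

Since the action is faithful, $H$ contains no non-trivial normal subgroup of $S$.

\begin{proposition}
\label{proposition:types}
One of the following holds:
\begin{enumerate}
\item[(a)] $S$ is a torus acting simply transitively on $O$, and $\GG$ acts irreducibly on its space of rational characters;
\item[(b)] $S$ is semisimple and $X=O$;
\item[(c)] $S$ is semisimple, $H$ is reductive, and either $H$ is finite or $\fh$ is its own normalizer in $\fs$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $S$ is not semisimple. Let $Z$ be the centre of its unipotent radical if this radical is non-trivial, and the connected centre of $S$ otherwise. Lemma~\ref{lemma:primitive} gives $ZH^0=S$, so the commutative group $Z$ acts simply transitively on $O$.

If $Z$ is unipotent, then $O$ is an affine space on which $GS$ acts by affine maps. Its projective completion is a model, so $X$ is a projective space by $(\bigstar)$. This is absurd, because $\Aut^0(X)$ is not semisimple. Thus $Z$ is a central torus. Then $H$ acts trivially on $O$, so $S=Z$, and Lemma~\ref{lemma:primitive} gives (a).

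Now let $S$ be semisimple. If $H$ has a non-trivial unipotent radical, the Borel--Tits construction \cite[\S30.3]{Humphreys} canonically attaches to it a proper parabolic subgroup containing $H$. By Lemma~\ref{lemma:primitive}, this subgroup is $H^0$, and we get (b). If $H$ is reductive and infinite, we apply Lemma~\ref{lemma:primitive} to the identity component of the normalizer of $H^0$ and get (c).
\end{proof}

\begin{lemma}
\label{lemma:no-small}
If $H$ is finite in case \textup{(c)}, then $\Ad(H)$ has no small elements other than $1$.
\end{lemma}

\begin{proof}
If $\Ad(h)$ is small, the exponents $x\in(-\frac1{13},\frac1{13})$ of its eigenvalues define a real grading of $\fs$. Hence $\log\Ad(h)=\ad(\xi_h)$ for a semisimple element $\xi_h\in\fs$, and $\ad(\xi_h)$ is a polynomial in $\Ad(h)$. By Lemma~\ref{lemma:Frobenius}, the elements $\xi_h$ span a toral subalgebra $\ft$. It is normalized by $H$.

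For $\gamma\in\GG_o$, the toral subalgebra $\gamma(\ft)$ is also normalized by $H$, and hence by every $\xi_h$. The normalizer of a toral subalgebra in $\fs$ equals its centralizer, so $[\ft,\gamma(\ft)]=0$. Thus the subalgebras $\gamma(\ft)$ span a $\GG_o$-invariant toral subalgebra. If it is non-zero, its connected centralizer in $S$ contradicts Lemma~\ref{lemma:primitive}.
\end{proof}

\section{Two inequalities}
\label{section:inequalities}

In Sections~\ref{section:inequalities} and~\ref{section:large}, we assume that case (c) of Proposition~\ref{proposition:types} holds, and we use the notation of Section~\ref{subsection:homogeneous}.

Since $O$ is affine, $E=X\setminus O$ is a non-zero divisor. Its components are linearly independent in $\Cl(X)\otimes\QQ$, so $\GG$ permutes them transitively. Hence the number $a_F$ is the same for all of them. We denote it by $a$. Then
$$
-K_X\sim_\QQ aE,
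$$
so that $a>0$ and $E$ is ample.

Call a finite set $\Sigma$ of dominant weights \emph{symmetric} if it contains $0$ and is stable under all automorphisms of the Dynkin diagram of $S$. Let $W_\Sigma\subset\CC[O]$ be the sum of the isotypic components with highest weights in $\Sigma$. This space is finite-dimensional. It is preserved by $\GG$ and by every automorphism of $O$ that normalizes $S$.

We write $\delta(W_\Sigma)$ for the common value of $\delta_F(W_\Sigma)$ on the components of $E$. It is a positive integer unless $W_\Sigma=\CC$.

\subsection{A consequence of rigidity}
The next statement is a form of the converse to the Noether--Fano inequality. Symmetry of $\Sigma$ allows us to deduce it from rigidity rather than from super-rigidity.

\begin{proposition}
\label{proposition:NF}
Let $\Sigma$ be symmetric, suppose that $W=W_\Sigma\ne\CC$, and put $\tau=a/\delta(W)$. Then
$$
a_F\leqslant\tau\,\delta_F(W)
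$$
for every boundary divisor $F$. Moreover, let $Y$ be any smooth projective $S$-equivariant compactification of $O$ on which $W$ defines a morphism. Then equality can hold only if $F$ is a divisor on $Y$.
\end{proposition}

\begin{proof}
For such a variety $Y$, the divisor $M=\sum\delta_F(W)F$ is base point free, and
$$
D_Y(t)=\sum_{F\subset Y}\big(t\,\delta_F(W)-a_F\big)F\sim_\QQ K_Y+tM.
$$
If $\pi\colon Y'\to Y$ is a morphism of two such compactifications, then $D_{Y'}(t)=\pi^*D_Y(t)+K_{Y'/Y}$, and $K_{Y'/Y}$ contains every exceptional divisor with a positive coefficient. So both assertions follow once we show that $D_Y(\tau)$ is effective for one choice of $Y$.

Choose $Y$ to be $GS$-equivariant and defined over $\Bbbk$. Apply Lemma~\ref{lemma:primitive} to the connected stabilizer of the image of $o$ in $\PP(W^*)$. It shows that $O\to\PP(W^*)$ has finite fibres, so $M$ is big.

First run the equivariant $K_Y$-Minimal Model Program over $\PP(W^*)$. On its output, $M$ is still base point free, and $K+tM$ is nef for $t\geqslant2\dim X$ by the cone theorem. Then run the equivariant Minimal Model Program with scaling of $M$. Since $M$ is big and $Y$ is uniruled, it ends with a model $X'$ by \cite{BCHM}. Let $t_0>0$ be the last scaling constant. The birational contraction $Y\dashrightarrow X'$ is $(K_Y+t_0M)$-non-positive. The base of $X'$ is a point by $(\bigstar)$, so the push-forward of $D_Y(t_0)$ to $X'$ is numerically trivial.

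By $(\bigstar)$, there is an isomorphism $X'\cong X$. In particular $\Aut^0(X')=S$, so this isomorphism restricts to an automorphism of $O$ that normalizes $S$. Such an automorphism preserves $W$ and the line spanned by $\Omega$. Hence $a_F=a$ and $\delta_F(W)=\delta(W)$ for every component $F$ of $E'=X'\setminus O$.

The push-forward of $D_Y(t_0)$ is therefore $(t_0\delta(W)-a)E'$. Thus $t_0=\tau$, and this push-forward is the zero divisor. Non-positivity now gives $D_Y(\tau)\geqslant0$.
\end{proof}

Applying this to the divisors in Lemma~\ref{lemma:central}, we get

\begin{corollary}
\label{corollary:weights}
For every symmetric $\Sigma$ and every dominant cocharacter $\lambda\ne0$, one has
$$
\delta(W_\Sigma)\big(1+\langle\kappa,\lambda\rangle\big)\leqslant a\max_{\mu\in\Sigma\cap\Lambda^+}\langle\mu,\lambda\rangle.
$$
\end{corollary}

\subsection{The upper bound}
We now compare two estimates for the volume of a large subset of $O$. The link between such volumes and pole orders is familiar from the study of points of bounded height, see \cite{CLT}.

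\begin{proposition}
\label{proposition:upper}
One has $a\leqslant1+\langle\kappa,\lambda\rangle$ for every dominant cocharacter $\lambda\ne0$.
\end{proposition}

\begin{proof}
We may assume that $a>1$. Let $V$ be the simple $S$-module of highest weight $2\rho$. Equip $\End(V)$ with the operator norm of a Hermitian form invariant under a maximal compact subgroup $K\subset S$. For $g\in K\exp(\xi)K$ with $\xi$ real and dominant, we have $\|g\|=e^{\langle2\rho,\xi\rangle}$. In these coordinates, the Haar measure has density $\prod_{\alpha>0}\sinh^2\langle\alpha,\xi\rangle\leqslant\|g\|^2$. Hence the set $S_R=\{g\in S:\|g\|\leqslant R\}$ satisfies
\begin{equation}
\label{equation:Haar}
\mathrm{vol}(S_R)\leqslant\mathrm{const}\cdot R^2(\log R)^{\mathrm{rk}\,S}\qquad\text{for }R\geqslant2.
\end{equation}

Let $H$ act on $\End(V)$ by right multiplication. Choose homogeneous invariants $f_1,\ldots,f_s$ of one degree $d>0$ whose common zero set is the null cone. As in \cite{KN}, consider the closed cone of vectors that have minimal norm in their $H$-orbits. It meets the null cone only at $0$. By compactness and homogeneity, there is $c_1>0$ such that
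$$
\|z\|\leqslant c_1\max_j|f_j(z)|^{1/d}
$$
for all vectors $z$ in this cone.

We regard the $f_j$ as functions on $O$, and we put
$$
O_R=\big\{x\in O:\ |f_j(x)|\leqslant R^d\text{ for all }j\big\}.
$$
Every coset $gH$ has closed image in $\End(V)$, so it has an element of minimal norm. Thus $O_R$ lies in the image of $S_{c_1R}$. In particular, some $f_j$ is non-constant on $O$.

Let $\mathcal{N}$ be a compact neighbourhood of $1$ in $H$. Then $S_{c_1R}\,\mathcal{N}\subseteq S_{c_2R}$ for some constant $c_2$. We use the invariant measure $|\Omega|$ on $O$. Integration along the fibres of $S\to O$ gives
\begin{equation}
\label{equation:volume}
\mathrm{vol}(O_R)\,\mathrm{vol}(\mathcal{N})\leqslant\mathrm{const}\cdot\mathrm{vol}(S_{c_2R}).
\end{equation}

Let $\Sigma$ be the set of dominant weights $\mu$ such that $2d\rho-\mu$ is a sum of positive roots. It is symmetric. It contains the highest weights of the self-dual module $V^{\otimes d}$, so $f_j\in W_\Sigma$. Put $\delta=\delta(W_\Sigma)\geqslant1$.

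Take a small polydisc around a general point of $E$, in which $E=\{z_1=0\}$. There we have $|f_j|\leqslant\mathrm{const}\cdot|z_1|^{-\delta}$, and $|\Omega|$ is comparable to $|z_1|^{-2a}$ times the Lebesgue measure. So $O_R$ contains the part of the polydisc where $|z_1|\geqslant\mathrm{const}\cdot R^{-d/\delta}$, and
$$
\mathrm{vol}(O_R)\geqslant\mathrm{const}\cdot R^{2(a-1)d/\delta}
$$
for large $R$. Comparing this with \eqref{equation:Haar} and \eqref{equation:volume}, we get $(a-1)d\leqslant\delta$.

Finally, let $\mu\in\Sigma\cap\Lambda^+$. Average $2d\rho-\mu$ over the Weyl group of $L$. The weight $\mu$ does not change, the average of $2\rho$ is $\kappa$, the roots of $L$ have average zero, and the roots of $P_u$ are permuted. Hence $d\kappa-\mu$ is a non-negative combination of positive roots, and $\langle\mu,\lambda\rangle\leqslant d\langle\kappa,\lambda\rangle$. Corollary~\ref{corollary:weights} now gives
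$$
(a-1)\big(1+\langle\kappa,\lambda\rangle\big)\leqslant a\langle\kappa,\lambda\rangle,
$$
which is the required inequality.
\end{proof}

\subsection{The lower bound}

\begin{proposition}
\label{proposition:lower}
Let $\lambda$ be a dominant rational cocharacter such that $\langle\alpha,\lambda\rangle\leqslant1$ for every root $\alpha$. Then $\langle\kappa,\lambda\rangle<13a$.
\end{proposition}

\begin{proof}
Suppose that $\langle\kappa,\lambda\rangle\geqslant13a$. For $j\geqslant1$, let $W_j=W_\Sigma$, where $\Sigma$ consists of the dominant weights that are sums of at most $j$ roots. This set is symmetric and contains the highest weights of $\fs^{\otimes j}$. Applying Corollary~\ref{corollary:weights} to an integral multiple of $\lambda$, we get
\begin{equation}
\label{equation:poles}
\delta(W_j)<\frac{j}{13}.
\end{equation}

Suppose first that $H$ is infinite. To $x\in O$ attach the orthogonal projector of $\fs$ onto the Lie algebra of its stabilizer. This is an equivariant morphism $O\to\End(\fs)$. It is non-constant, because $\fh$ is not an ideal. Its coordinates lie in $W_2$, so $\delta(W_2)\geqslant1$, which contradicts \eqref{equation:poles}.

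Thus $H$ is finite. Take a small disc with coordinate $t$ that meets $E$ transversally at a general point, for $t=0$. Lift the punctured disc through the finite \'etale cover $S\to O$. We obtain a Puiseux arc $g(t)$ in $S$, whose monodromy is right multiplication by some $h\in H$.

Let $\varphi$ be a matrix coefficient of the adjoint representation. It is a root of the polynomial
$$
\prod_{h'\in H}\big(y-\varphi(gh')\big),
$$
in which the coefficient of $y^{|H|-j}$ lies in $W_j$. By \eqref{equation:poles}, the Puiseux series $\varphi(g(t))$ has order greater than $-\frac1{13}$. This applies to all entries of $\Ad(g(t))$. It also applies to those of $\Ad(g(t))^{-1}$, which is the transpose of $\Ad(g(t))$ for the Killing form.

Let $v$ be an eigenvector of $\Ad(h)$, and let $x$ be the order of the series $\Ad(g(t))v$. The bounds on the matrix and on its inverse give $|x|<\frac1{13}$. Monodromy multiplies the leading term of this series by $e^{2\pi ix}$, so this number is the eigenvalue of $v$. Hence $\Ad(h)$ is small, and $\Ad(h)=1$ by Lemma~\ref{lemma:no-small}.

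The entries of $\Ad(g(t))$ are therefore Laurent series of order greater than $-1$, so they are holomorphic at $t=0$. Since $\Ad\colon S\to\End(\fs)$ is a finite morphism, $g(t)$ has a limit in $S$. Then the centre of our disc lies in $O$, which is absurd.
\end{proof}

\section{Proof of Theorem~\ref{theorem:main} (large groups)}
\label{section:large}

Let $\fs=\fs_1\oplus\cdots\oplus\fs_k$ be the decomposition into simple ideals, and let $\theta_i^\vee$ be the coroot of the highest root of $\fs_i$. It is a dominant cocharacter.

\begin{lemma}
\label{lemma:factors}
One has $k\leqslant51$.
\end{lemma}

\begin{proof}
Put $b=\min_i\langle\kappa,\theta_i^\vee\rangle\geqslant1$. Proposition~\ref{proposition:upper} gives $a\leqslant2b$. Proposition~\ref{proposition:lower} for $\lambda=\frac12\sum\theta_i^\vee$ gives $kb/2<26b$.
\end{proof}

The rest of this section is devoted to the following result.

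\begin{proposition}
\label{proposition:rank}
No simple ideal of $\fs$ is isomorphic to $\mathfrak{sl}_N$, $\mathfrak{so}_N$ or $\mathfrak{sp}_N$ with $N\geqslant300$.
\end{proposition}

Suppose that $\fs_1$ is such an ideal, and let $V$ be its natural module of dimension $N$. In the orthogonal and symplectic cases, all decompositions of $V$ below are orthogonal. We will describe $O$ and then exhibit a model that is not isomorphic to $X$.

\begin{lemma}
\label{lemma:block}
For a suitable $o\in O$, there is a decomposition $V=V'\oplus V''$ with $\dim V'>\frac N2$ such that $\fh$ contains the corresponding subalgebra $\fl=\mathfrak{sl}(V')$, $\mathfrak{so}(V')$ or $\mathfrak{sp}(V')$ of $\fs_1$.
\end{lemma}

\begin{proof}
By Proposition~\ref{proposition:upper}, we have $a\leqslant1+\langle2\rho,\theta_1^\vee\rangle<2N$. On the first simple factor, $P$ is the stabilizer of a flag in $V$, which is isotropic in the orthogonal and symplectic cases. Let $m$ be the dimension of a member of this flag.

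In the linear case, let $\lambda$ be the $m$-th fundamental coweight. In the other two cases, let $\lambda$ have eigenvalue $\frac12$ on this member, $-\frac12$ on its dual, and $0$ on the rest of $V$. Then $\lambda$ satisfies the hypotheses of Proposition~\ref{proposition:lower}. All roots that are positive on $\lambda$ are roots of $P_u$, so in the three cases $\langle\kappa,\lambda\rangle$ equals
$$
m(N-m),\qquad\tfrac12m(N-m-1),\qquad\tfrac12m(N-m+1).
$$
If $\frac N4\leqslant m\leqslant\frac{3N}4$, this is at least $\frac N8\big(\frac{3N}4-1\big)\geqslant28N>13a$, which is impossible. (In the last two cases, we use $m\leqslant\frac N2$.)

So every member of the flag has dimension or codimension less than $\frac N4$. Hence the Lie algebra of $[L,L]$ contains a subalgebra $\fl$ as required. It remains to take a point $o$ fixed by $[L,L]$.
\end{proof}

\begin{lemma}
\label{lemma:Grassmann}
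The group $\GG$ permutes the ideals $\fs_i$ transitively. There are an integer $r$ with $1\leqslant r<\frac N2$ and decompositions $V_i=U_i\oplus R_i$ of their natural modules with $\dim R_i=r$ such that $\fh$ is the stabilizer of these decompositions.
\end{lemma}

\begin{proof}
The algebra $\fk=\fh\cap\fs_1$ is the Lie algebra of a reductive group, so $V$ is a semisimple $\fk$-module. We claim that it is not simple.

Write $\fs_1=\fl\oplus\fp\oplus\fz$, where $\fp$ is the off-diagonal part for $V=V'\oplus V''$, and $\fz$ is the centralizer of $\fl$. In the orthogonal and symplectic cases, this is the isotypic decomposition under $\fl$, and $\fp\cong\Hom(V'',V')$. In the linear case, $\fp$ splits further into two isotypic components $\Hom(V'',V')$ and $\Hom(V',V'')$.

The algebra $\fk$ is the sum of its intersections with these components. Its intersection with $\Hom(V'',V')$ is $\Hom(V''/V_0,V')$ for a subspace $V_0\subseteq V''$. This subspace is preserved by $\fk\cap\fz$ and is killed by the other components of $\fk$, so it is a $\fk$-submodule.

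If $V$ is simple, then $V_0=0$. Arguing in the same way with $V^*$ in the linear case, we get $\fk\supseteq\fl\oplus\fp$. But $\fl\oplus\fp$ generates $\fs_1$, because $\fp+[\fp,\fp]$ is an ideal, and $\fl=\fs_1$ if $\fp=0$. Then $\fh$ contains $\fs_1$, which is impossible. This proves the claim.

Since $V'$ is the only non-trivial simple $\fl$-submodule of $V$, it lies in a simple $\fk$-summand $U_1$. This is the unique simple summand of dimension greater than $\frac N2$, and it has a unique invariant complement $R_1\ne0$. If $V$ carries a form, then $U_1^\perp$ is too small to contain $U_1$, so $R_1=U_1^\perp$. Let $\fq_1\subsetneq\fs_1$ be the stabilizer of $V=U_1\oplus R_1$. It is its own normalizer in $\fs_1$.

The subalgebra $\fq_1$ depends only on the pair $(\fs_1,\fk)$, because semilinear automorphisms of $\fs_1$ take $V$ to $V$ or $V^*$. So we get such a subalgebra $\fq_i$ in each ideal in the $\GG_o$-orbit of $\fs_1$, and their sum $\fq$ is $\GG_o$-invariant. Let $\fs'$ be the sum of the remaining simple ideals. Since $H\subseteq\GG_o$ normalizes $\fq$, we have $\fh\subseteq\fq\oplus\fs'$. Equality holds by Lemma~\ref{lemma:primitive}. Then $\fs'=0$, because $\fh$ contains no non-zero ideal of $\fs$.
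\end{proof}

Thus $O$ is a finite \'etale cover of the variety $\overline O$ of all $k$-tuples of such decompositions, which is the conjugacy class of $\fh$. In the linear and symplectic cases, the stabilizer of a decomposition in the simply connected group is connected, so $O=\overline O$. In the orthogonal case, $O=\widetilde O/\Gamma$, where
$$
\widetilde O=\Big(\mathrm{SO}_N/(\mathrm{SO}_r\times\mathrm{SO}_{N-r})\Big)^k,
$$
and $\Gamma$ is a subgroup of the group $(\ZZ/2)^k$ of deck transformations of $\widetilde O\to\overline O$.

\begin{lemma}
\label{lemma:orthogonal}
In the orthogonal case, one has $kr\leqslant2$.
\end{lemma}

\begin{proof}
The group $S$ is a quotient of $\mathrm{SO}_N^k$. We use the standard coordinates $e_1,e_2,\ldots$ on the weights and cocharacters of each factor. Proposition~\ref{proposition:upper} for the cocharacter $e_1$ of one factor gives $a\leqslant N-1$.

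Let $\pi_i\colon O\to\End(V_i)$ be given by the orthogonal projector onto $R_i$. Its entries lie in $W_\Sigma$, where $\Sigma$ consists of $0$ and the weights $2e_1$ of the $k$ factors. Hence $\delta(W_\Sigma)\geqslant1$.

Let $v_1,\ldots,v_r$ be a basis of the $B$-invariant isotropic subspace of dimension $r$ in $V_i$. The determinant of the matrix $\big((\pi_iv_j,v_l)\big)_{j,l}$ is a non-zero highest weight vector in $\CC[O]$ of weight $2(e_1+\cdots+e_r)$. So this weight is a character of $L$.

Let $\lambda$ be the sum of the cocharacters $e_1+\cdots+e_r$ of all factors. By the previous paragraph, it is orthogonal to the roots of $L$. Thus $\langle\kappa,\lambda\rangle=\langle2\rho,\lambda\rangle=kr(N-r-1)$. Corollary~\ref{corollary:weights} gives
$$
kr(N-r-1)<2a\leqslant2(N-1).
$$
Since $r<\frac N2$ and $N\geqslant300$, this forces $kr\leqslant2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:rank}]
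In the orthogonal case with $k=2$, the subgroup $\Gamma$ is invariant under exchanging the factors, by Lemma~\ref{lemma:Grassmann}. So $O$ appears in the following table, together with a rational homogeneous compactification $X'$. Here $q$ is the quadratic form on $V$, and we put $\mathcal{Q}_0=\{q(x)=0\}\subset\PP(V)$ and $\mathcal{Q}_1=\{q(x)=t^2\}\subset\PP(V\oplus\CC)$.
\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|}
\hline
$\fs_1$ & $(k,r)$ & $O$ & $X'$\\
\hline\hline
$\mathfrak{sl}_N$ & any & $\overline O$ & $\big(\Gr(r,V)\times\Gr(N-r,V)\big)^k$\\
\hline
$\mathfrak{sp}_N$ or $\mathfrak{so}_N$ & any & $\overline O$ & $\Gr(r,V)^k$\\
\hline
$\mathfrak{so}_N$ & $(1,1)$ or $(2,1)$ & $\widetilde O$ & $\mathcal{Q}_1^k$\\
\hline
$\mathfrak{so}_N$ & $(1,2)$ & $\widetilde O$ & $\mathcal{Q}_0\times\mathcal{Q}_0$\\
\hline
$\mathfrak{so}_N$ & $(2,1)$ & $\widetilde O/\text{diagonal}$ & $\{q(x)=q(y)\}\subset\PP(V\oplus V)$\\
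\hline
\end{tabular}
\end{center}
In the fourth row, an oriented non-degenerate plane corresponds to the ordered pair of its isotropic lines.

We claim that the action of $\GG$ extends to $X'$. Each triple $(S,O,X')$ in the table can be defined over $\QQ$, so it suffices to extend the complex automorphisms of $O$ that normalize $S$. The automorphisms they induce on $\fs$ are realized by permutations of the factors, by linear maps of the $V_i$ (preserving the form, if there is one), and by dualities in the linear case. Those acting trivially on $\fs$ are deck transformations over $\overline O$. These are sign changes or, in the fourth row, the exchange of the two quadrics. All these maps are regular on $X'$, which proves the claim.

Using $\Omega$, we identify the spaces $H^0(X',-2mK_{X'})$ with $\GG$-invariant subspaces of $\CC[O]$. Hence $X'$ descends to a $GS$-variety over $\Bbbk$. A rational homogeneous variety has no non-trivial birational contractions, so $X'$ is the total space of a model. By $(\bigstar)$, we have $X\cong X'$. Then $S=\Aut^0(X)$ is transitive on $X$, which is absurd, because $O$ is affine.
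\end{proof}

\section{Proof of Theorem~\ref{theorem:main} (bounded groups)}
\label{section:bounded}

Let $\mathcal{E}$ be the set of isomorphism classes of all complex varieties $X$ that occur in case (c) of Proposition~\ref{proposition:types}, for all $\Bbbk$, $X_\Bbbk$ and $G$. Cases (a) and (b) give assertions (i) and (ii) of Theorem~\ref{theorem:main}. The bounds on $\Aut^0(X)$ for $X\in\mathcal{E}$ follow from Lemma~\ref{lemma:factors} and Proposition~\ref{proposition:rank}. So the next two lemmas complete the proofs of Theorems~\ref{theorem:main} and~\ref{theorem:fields}.

\begin{lemma}
Up to isomorphism, only finitely many pairs $(S,H)$ arise from members of $\mathcal{E}$.
\end{lemma}

\begin{proof}
By Section~\ref{section:large}, there are finitely many possibilities for $S$. Fix one of them.

Suppose that $H$ is infinite. There are finitely many conjugacy classes of semisimple subalgebras of $\fs$, see \cite{Richardson}, so we may fix $[\fh,\fh]$. Its centralizer $\fz$ in $\fs$ is reductive, and the centre of $\fh$ is a toral subalgebra of $\fz$. It is a maximal one, because $\fh$ is its own normalizer. This determines $\fh$ up to conjugacy. The group $H$ lies between $H^0$ and its normalizer, in which $H^0$ has finite index.

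Suppose that $H$ is finite. We may assume that it lies in a fixed maximal compact subgroup $K\subset S$. By Lemma~\ref{lemma:no-small}, the group $\Ad(H)$ meets a fixed neighbourhood of $1$ in $\Ad(K)$ only at $1$. So $|H|$ is bounded. It remains to recall that $S$ has finitely many conjugacy classes of subgroups of any given finite order.
\end{proof}

\begin{lemma}
Each pair $(S,H)$ arises from only finitely many members of $\mathcal{E}$.
\end{lemma}

\begin{proof}
Fix a symmetric set $\Sigma$ with $W_\Sigma\ne\CC$. Fix also a smooth projective $S$-equivariant compactification $Y$ of $O=S/H$ on which $W_\Sigma$ defines a morphism. These choices do not depend on $X$, $G$ or $\Bbbk$.

The components of $E=X\setminus O$ give equality in Proposition~\ref{proposition:NF}. Hence they are among the finitely many boundary divisors on $Y$. On the other hand, they determine $X$. Indeed, $E$ is ample, and $H^0(X,mE)$ consists of the functions in $\CC[O]$ with poles of order at most $m$ along these divisors.
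\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:main}]
Reductivity follows from Proposition~\ref{proposition:types}. Rational homogeneous varieties are K\"ahler--Einstein. In case (a), we have $\dim X\geqslant2$, and $\GG$ acts irreducibly on the rational characters of $S$. The barycentre of the anticanonical polytope is $\GG$-invariant, so it is zero. Then $X$ is K\"ahler--Einstein by \cite{BB}.
\end{proof}

\section{Five exceptional Fano varieties}
\label{section:examples}

Let $X$ be one of the varieties in Theorem~\ref{theorem:examples}. By \cite{Ruzzi}, it is a smooth non-homogeneous Fano variety of Picard rank $1$. In particular, it is not toric. The group $S=\Aut^0(X)$ has an open orbit $O$, which is the symmetric space listed in Appendix~\ref{section:table}. The divisor $E=X\setminus O$ is irreducible, and $\mathrm{Pic}(O)=0$.

The monoid $\Lambda^+$ is freely generated by the weights $\mu_1$ and $\mu_2$ in the table, and $\kappa=m(\mu_1+\mu_2)$ for the number $m$ given there. The valuation cone of a symmetric space is a restricted Weyl chamber \cite{Vust}, so every boundary divisor $F$ arises from Lemma~\ref{lemma:central}. Thus $F$ determines coprime positive integers $p$ and $q$ such that
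$$
a_F=1+m(p+q),
$$
and the simple module of highest weight $u\mu_1+v\mu_2$ has a pole of order $up+vq$ along $F$.

\begin{proof}[Proof of Theorem~\ref{theorem:examples}]
Let $\mathcal{M}$ be an $\Aut(X)$-invariant mobile linear system. It is given by an invariant subspace $W\subset\CC[O]$. We have $\tau\mathcal{M}\sim_\QQ-K_X$ for $\tau=a_E/\delta_E(W)$. By the Noether--Fano inequality (see \cite[Chapter~3]{CS16} and \cite[\S6]{CDK}), it suffices to show that $(X,\tau\mathcal{M})$ is canonical. This can be checked on an equivariant log resolution. So we must show that the discrepancy $\tau\delta_F(W)-a_F$ of every boundary divisor $F$ is non-negative.

Choose a weight $u\mu_1+v\mu_2$ of a simple summand of $W$ whose pole order along $E$ is $\delta_E(W)$.

Suppose that $X$ is one of the four hyperplane sections. Let $J$ be the Jordan algebra of Hermitian $3\times3$ matrices over the complex composition algebra of dimension $m$, and let $x^\#$ be the adjugate of $x\in J$. Then $O=\{\det x=1\}$, and $X$ is the closure of its image under $x\mapsto[1:x:x^\#]$, see \cite[\S2.3]{CFL}. The involution $x\mapsto x^\#$ is regular on $X$ and exchanges $\mu_1$ and $\mu_2$. Hence $(p,q)=(1,1)$ for $E$, so that $a_E=2m+1$ and $\delta_E(W)=u+v$. Moreover, the weight $v\mu_1+u\mu_2$ also occurs in $W$. For every $F$, this gives $\delta_F(W)\geqslant\frac12(u+v)(p+q)$, so
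$$
\tau\delta_F(W)-a_F\geqslant\frac{(2m+1)(p+q)}2-1-m(p+q)=\frac{p+q}2-1\geqslant0.
$$

Suppose that $X$ is the Cayley Grassmannian. In terms of the simple roots of $G_2$, we have $\mu_1=4\alpha_1+2\alpha_2$ and $\mu_2=6\alpha_1+4\alpha_2$. Hence $\frac32p\leqslant q\leqslant2p$ for every $F$. It follows that $a_F=1+p+q\geqslant4$, with equality only for $(p,q)=(1,2)$. The Fano index of $X$ is $4$ by \cite{Manivel}, so $E$ corresponds to $(1,2)$, and $\tau=4/(u+2v)$. For every $F$, we have $4p\geqslant a_F$ and $2q\geqslant a_F$. Therefore
$$
\tau\delta_F(W)\geqslant\frac{4(up+vq)}{u+2v}\geqslant a_F,
$$
as required.
\end{proof}

\appendix

\section{Table of the five exceptional varieties}
\label{section:table}

In the first four rows, $X$ is a general hyperplane section of the indicated variety. The $\varpi_i$ are the fundamental weights in Bourbaki's numbering, and $-K_X\sim aE$.

\begin{center}
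\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c||c|c|c|c|c|}
\hline
 & $\dim X$ & $O$ & $\mu_1,\ \mu_2$ & $m$ & $a$\\
\hline\hline
$\mathrm{LG}(3,6)$ & $5$ & $\mathrm{SL}_3/\mathrm{SO}_3$ & $2\varpi_1,\ 2\varpi_2$ & $1$ & $3$\\
\hline
$\Gr(3,6)$ & $8$ & $(\mathrm{SL}_3\times\mathrm{SL}_3)/\mathrm{SL}_3$ & $\varpi_1+\varpi_2',\ \varpi_2+\varpi_1'$ & $2$ & $5$\\
\hline
$\mathrm{OG}_+(6,12)$ & $14$ & $\mathrm{SL}_6/\mathrm{Sp}_6$ & $\varpi_2,\ \varpi_4$ & $4$ & $9$\\
\hline
$E_7/P_7$ & $26$ & $E_6/F_4$ & $\varpi_1,\ \varpi_6$ & $8$ & $17$\\
\hline
Cayley Grassmannian & $8$ & $G_2/\mathrm{SO}_4$ & $2\varpi_1,\ 2\varpi_2$ & $1$ & $4$\\
\hline
\end{tabular}
\end{center}

\end{document}
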